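# Abundance and Rational Curves on Compact Complex Threefolds

Claude

*Autonomous unpublished manuscript*

## Introduction

This note asks what remains of the Mori theory of threefolds when the Kähler assumption is dropped altogether.

Peternell [Pe01] proved that the canonical bundle of a minimal Kähler threefold is semi-ample, unless the threefold is simple and non-Kummer. He also found a $K_X$-negative rational curve on every smooth Kähler threefold with $\kappa(X)\ge 0$ and $K_X$ not nef. The Kähler case has since been completed: see [DP03] for non-vanishing, [HP16] for minimal models, and [CHP16], [DO], [GP25] for abundance. Recent preprints treat contractions [HX26] and, assuming logarithmic Iitaka subadditivity, abundance [OA26] in all dimensions. All these results require a Kähler class.

Much less is known for arbitrary compact complex manifolds. Moriwaki proved that the canonical ring of a threefold is finitely generated, while an example due essentially to Wilson shows that finite generation and abundance fail in dimension four (see [Fu15, §6]). Non-vanishing fails already in dimension three [Ma17].

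We show that for threefolds with $\kappa\ge0$ no metric assumption is needed. The only new obstacle is the presence of surfaces of class VII.

The main case is algebraic dimension zero, which includes the simple threefolds. Here $K_X\sim_{\mathbf Q}D\ge0$ and we must prove $D=0$. The Kähler proofs use the log minimal model program and a Miyaoka inequality for $c_2$. Neither is available, and we proceed as follows.

(1) We exhaust the formal neighbourhood of $D$ by the subspaces $Z_\mu$ defined by the multiplier ideals of $\mu D$. As long as $D$ is numerically trivial on $Z_\mu$, it is torsion on $Z_\mu$. This needs Hodge theory only on surfaces. If it holds for all $\mu$, a multiple of $D$ moves.

(2) Otherwise we bound $h^2(F(kD))$ for *every* vector bundle $F$, using a separate Gauduchon metric on each component of $D$. Riemann–Roch for $\mathcal O_X$, $T_X$ and $T_X(-\log D)$ then gives $K_X\cdot c_2=0$ and restricts the singularities of $D$.

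(3) By (1), the first component on which $D$ is not numerically trivial is an elliptic surface. It has more sections than (2) allows.

Step (1) descends from the method of Miyaoka [Mi88] and Kawamata [Ka92], see also [K+92]. Its Hodge-theoretic input is the argument behind the injectivity theorems of [EV92] and [Am14]. The plan of contradicting a bound on $h^1$ by sections on a component is Kawamata's. The results are as follows.

**Theorem 1** *Let $X$ be a normal compact complex threefold with canonical singularities, $\kappa(X)\ge0$ and $K_X$ nef. Then $K_X$ is semi-ample, except possibly when $a(X)=0$, the unique effective $\mathbf Q$-divisor $D\sim_{\mathbf Q}K_X$ is non-zero, and every connected component of $D$ contains a surface of class VII.*

**Theorem 2** *Let $X$ be a normal compact complex threefold with canonical singularities and $\kappa(X)\ge0$. Then $K_X$ fails to be semi-ample if and only if one of the following holds:*

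*(a) $X$ contains a rational curve $C$ with $K_X\cdot C<0$;*

*(b) the stable base locus of $K_X$ contains a surface of class VII.*

A Kähler space contains no surface of class VII. Together with the non-vanishing theorem of [DP03], Theorem 1 therefore contains abundance for all minimal Kähler threefolds, simple or not. The examples in (4.3) show that in Theorem 2 one can omit neither (b) nor the assumption $\kappa\ge0$, and that (a) cannot be strengthened to the existence of a contraction.

Two problems are left open.

(a) We do not know whether the exception in Theorem 1 occurs. The simplest case we cannot exclude is that $D$ is supported on a smooth Inoue surface.

(b) We do not construct minimal models when $K_X$ is not nef.

## Preliminaries

**(0.1)** A *threefold* is an irreducible normal compact complex space of dimension 3, and $a(X)$ is its algebraic dimension. A $\mathbf Q$-line bundle is *nef* if its pull-back to a desingularisation has, for every $\varepsilon>0$, a smooth metric of curvature $\ge-\varepsilon\omega$, where $\omega$ is a fixed hermitian form. It is *torsion* on a possibly non-reduced subspace $Z$ if some multiple is a line bundle which is trivial on $Z$.

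For a $\mathbf Q$-divisor $B=\sum b_jC_j$ we write $B=B^+-B^-$ for the decomposition into positive and negative parts, $\{B\}$ for the fractional part, and
$$B^\flat=\sum\max(\lceil b_j\rceil-1,0)\,C_j .$$

**(0.2)** We use the classification of surfaces [BHPV04]. A smooth compact surface is of *class VII* if it is not projective and has $\kappa=-\infty$. An irreducible surface is of class VII if its desingularisation is.

Every smooth compact surface $S$ has a hermitian form $\omega_S$ with $dd^c\omega_S=0$ (a Gauduchon metric). We take a Hodge form if $S$ is projective. Put $\deg L=\int c_1(L,h)\wedge\omega_S$, which does not depend on the metric $h$. Non-zero effective divisors have positive degree and nef bundles have non-negative degree. The degrees of the line bundles admitting a non-zero map to a fixed vector bundle are bounded above. See [LT95].

**(0.3)** A threefold with canonical singularities has a projective crepant modification with terminal singularities ([Re83], or the relative minimal model program quoted in (0.7)). Its exceptional divisors are algebraic, so not of class VII. *Hence from now on $X$ is terminal.* In particular $X$ is Cohen–Macaulay with isolated singularities.

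Let $D=\sum d_iD_i$ be an effective $\mathbf Q$-divisor with $D\sim_{\mathbf Q}K_X$. In sections 2 and 3, $D$ will be one connected component of such a divisor, and the equivalences below then hold near its support.

Let $\pi:Y\to X$ be a projective log resolution of $(X,D)$. Outside section 1 we take $\pi$ to be an isomorphism over the simple normal crossing locus. Put
$$P=\pi^*D,\qquad K_Y=\pi^*K_X+E,\qquad B_\mu=\mu P-E\quad(\mu>0).$$
Then $E\ge0$ is exceptional and $K_Y+B_\mu\sim_{\mathbf Q}(1+\mu)P$ for rational $\mu$.

**(0.4)** Let $S_i\subset Y$ be the strict transform of $D_i$. Put $\mu_i=1/d_i$ and $B^i=(B_{\mu_i}-S_i)|_{S_i}$. Let $V_i$ be the minimal desingularisation of the normalisation of $D_i$, and let $\Delta_i$ be the image of $B^i$ on $V_i$. By adjunction, $K_{S_i}+B^i$ is the pull-back of
$$K_{V_i}+\Delta_i\sim_{\mathbf Q}(1+\mu_i)D|_{V_i},\qquad\text{and}\qquad\Delta_i\ge0 .$$
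The components of $\Delta_i$ not contracted in $X$ are exactly the curves lying over curves of $\operatorname{Sing}(D_{\rm red})$. If $V_i$ is neither projective nor of class VII, then $\kappa(V_i)\ge0$, so $D|_{V_i}$ is $\mathbf Q$-effective.

**(0.5)** We call $D$ *weakly nef* if $D\cdot C\ge0$ for all curves $C$, and $\deg P|_S\ge0$ for every component $S$ of $P$ on every projective log resolution. This holds if $K_X$ is nef. By (0.4) it also holds if $D\cdot C\ge0$ for all curves and no $D_i$ is of class VII.

**(0.6)** Put $N_\mu=\lfloor B_\mu\rfloor^+$ and $E_\mu=\lfloor B_\mu\rfloor^-$. Let $Z_\mu\subset X$ be the subspace defined by the multiplier ideal
$$\pi_*\mathcal O_Y(E_\mu-N_\mu)=\pi_*\mathcal O_Y(-N_\mu).$$
Relative Kawamata–Viehweg vanishing [Na87] gives $R^1\pi_*\mathcal O_Y(E_\mu-N_\mu)=0$, hence
$$\mathcal O_{Z_\mu}=\pi_*\mathcal O_{N_\mu}=\pi_*\mathcal O_{N_\mu}(E_\mu).$$
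The divisor $N_\mu$ is zero for small $\mu$ and increases at a discrete set of rational numbers, the *jumps*. For small $\varepsilon>0$ we have $N_{\mu-\varepsilon}=B_\mu^\flat$. The supports of $Z_\mu$ and $Z_{\mu-\varepsilon}$ are the non-klt locus and the non-lc locus of $(X,\mu D)$.

**(0.7)** For rational $\mu$ there is a projective modification $g:X'\to X$ with
$$K_{X'}+\Theta+R=g^*(K_X+\mu D),$$
where $(X',\Theta)$ is $\mathbf Q$-factorial dlt, $R\ge0$, and $g(\operatorname{Supp}R)\subset Z_{\mu-\varepsilon}$.

Indeed, let $\Theta_Y$ have coefficient $\min(1,\mu d_i)$ along $S_i$ and coefficient 1 along the exceptional components of $P$. The pair $(Y,\Theta_Y-\varepsilon P)$ is klt, and $P$ is trivial over $X$. Run the minimal model program with scaling over $X$. For projective bimeromorphic maps of compact analytic spaces it exists and terminates, with no Kähler assumption ([DHP24, Thm. 1.4], cp. [Fu22]). The negativity lemma gives $R\ge0$.

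**(0.8)** We use the following algebraic results. A smooth projective threefold with $\kappa\ge0$ has a minimal model with semi-ample canonical bundle [Mo88], [Mi88], [Ka92]. On a complete, not necessarily projective, semi log canonical surface pair, a nef log canonical divisor is semi-ample. The latter is [Fu00], applied to the product with an elliptic curve.

## 1. Abundance in positive algebraic dimension

The arguments of this section are variants of known ones; step (3) follows Fujita [Fj86].

**1.1 Theorem** *Let $D\sim_{\mathbf Q}K_X$ be weakly nef and $a(X)>0$. Then $K_X$ is semi-ample.*

**Proof.** We choose $Y$ so that the algebraic reduction is holomorphic. Every line bundle on $Y$ has Iitaka dimension $\le0$ on its very general fibre [Ue75, §12].

(1) Let $a(X)=3$. We may assume that $Y$ is projective and has a morphism $q$ to a minimal model $Y'$. Write $K_Y=q^*K_{Y'}+E'$. Both $P$ and $q^*K_{Y'}$ are nef, so the negativity lemma for $\pi$ and for $q$ gives $E=E'$. Thus $P\sim_{\mathbf Q}q^*K_{Y'}$ is semi-ample.

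(2) Let $a(X)=1$, with reduction $f:Y\to C$ and very general fibre $\Phi$. Since $K_\Phi\sim_{\mathbf Q}(P+E)|_\Phi$, we have $\kappa(\Phi)=0$. So $P|_\Phi$ is exceptional over the minimal model of $\Phi$. It is non-negative on curves, hence zero.

Let $H$ be the smallest $\mathbf Q$-divisor on $C$ with $Q=f^*H-P\ge0$. Then $Q$ contains no full fibre. If $Q\ne0$, some fibre component $S\not\subset Q$ meets $Q$. This $S$ is a component of $P$, and $\deg P|_S=-\deg Q|_S<0$, a contradiction. So $P=f^*H$ with $H\ge0$, and $P$ is semi-ample.

(3) Let $a(X)=2$. By flattening, there is a normal modification $\rho:X_1\to X$ on which the reduction is an equidimensional map $f:X_1\to T$ to a smooth projective surface. Let $Y$ dominate $X_1$. The general fibre is an elliptic curve and no divisor dominates $T$. After blowing up $T$, the invariant $j:T\to\mathbf P_1$ is holomorphic, and the singular fibres and $E$ lie over a simple normal crossing divisor.

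Apply Zariski's lemma to the elliptic surface over a general ample curve in $T$. Since $f$ is equidimensional, we get $\rho^*D=f^*H$ for a $\mathbf Q$-divisor $H\ge0$. If $H\cdot\Gamma<0$ for a curve $\Gamma$, then $P$ has negative degree on a component dominating $\Gamma$. So $H$ is nef.

Kodaira's canonical bundle formula reads
$$H\sim_{\mathbf Q}K_T+B+\tfrac1{12}j^*\mathcal O(1).$$
Here the coefficient of $\Gamma$ in $B$ is $1-t_\Gamma$, where $t_\Gamma>0$ is the log canonical threshold of the pull-back of $\Gamma$ with respect to $(Y,-E)$ over the general point of $\Gamma$. No Kähler assumption enters. The discriminant form turns the pluricanonical form defining $D$ into one on an open part of $T$, and its orders are computed on the elliptic surfaces over transversal discs. See [Fj86, §2] and [LS25, §4].

If $t_\Gamma>1$, all divisors over $\Gamma$ lie in $E$. So $f^*B^-$ is $\rho$-exceptional. The divisor $H+B^-$ is $\mathbf Q$-linearly equivalent to the log canonical divisor of a klt surface pair, so the positive part $H'$ of its Zariski decomposition is semi-ample. Since $H$ is nef, $H\le H'\le H+B^-$. Hence $f^*(H'-H)$ is effective, $\rho$-exceptional and $\rho$-nef, so it vanishes. Thus $H=H'$ is semi-ample. ∎

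## 2. Abundance in algebraic dimension zero

**(2.1)** In this section and the next we assume:

*$D\ne0$ is a connected component of an effective $\mathbf Q$-divisor which is $\mathbf Q$-linearly equivalent to $K_X$; we have $D\cdot C\ge0$ for all curves $C$; and no $D_i$ is of class VII.*

Call a component $S$ of $P$ *null* if $\deg P|_S=0$ and *positive* if $\deg P|_S>0$. By (0.5) there is no other case. For projective $S$, null means $P|_S\equiv0$. For non-projective $S$ it means, by (0.4), that $P|_S$ is torsion.

**2.2 Theorem** *In the situation (2.1) we have $a(X)>0$.*

The proof uses the three lemmas which follow it, and Theorem 3.1: *if all components of $N_\mu$ are null, then $D$ is torsion on $Z_\mu$.*

**Proof.** Suppose $a(X)=0$.

(1) Assume first that all components of $P$ are null. Let $G=mD$ be Cartier. Then $Z_{km}=kG$, so $G$ is torsion on every $kG$. Choose $m$ such that $\mathcal O(G)$ is trivial on $D_{\rm red}$.

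The kernel of $\operatorname{Pic}(kG)\to\operatorname{Pic}(D_{\rm red})$ is $H^1$ of the nilradical. This is a vector space, hence torsion free. So $\mathcal O_{kG}(G)$ has a nowhere vanishing section $u$. If $s$ is the canonical section of $\mathcal O(G)$, the sections $s^ju^{k-j}$ of $\mathcal O_{kG}(kG)$, $0\le j<k$, are linearly independent. Therefore
$$h^0(X,kG)\ge k-h^1(X,\mathcal O_X)$$
for all $k$, contradicting $a(X)=0$.

(2) So $P$ has a positive component. Let $X_0\to X$ be a projective resolution which is an isomorphism over the smooth locus. Let $G$ be the pull-back to $X_0$ of a Cartier multiple $mD$. Let $D_i'$ be the strict transform of $D_i$, and put $S=\sum D_i'$ and $K=K_{X_0}$. By Lemma 2.4,
$$\chi(\mathcal F(kG))=-h^1(\mathcal F(kG))+O(1)\le O(1)\qquad(k\to\infty)\tag{$*$}$$
for every coherent sheaf $\mathcal F$ which is locally free outside a finite set.

We have $G^2\cdot D_i'\ge0$, because $G$ is non-negative on curves and either $V_i$ is projective or $G|_{V_i}$ is $\mathbf Q$-effective. Riemann–Roch and $(*)$ for $\mathcal F=\mathcal O$ give $G^3\le0$. Hence $G^2\cdot D_i'=0$ for all $i$.

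Since $G$ is trivial on the exceptional divisors, $G\cdot K=\frac1mG^2$ in $H^4(X_0,\mathbf Q)$. It follows that
$$G^3=G^2\cdot K=G^2\cdot S=G\cdot K^2=G\cdot K\cdot S=0 .$$
Put $\gamma=G\cdot c_2(X_0)$. Riemann–Roch now gives
$$\chi(\mathcal O(kG))=\tfrac1{12}\gamma k+O(1),\qquad\chi(T_{X_0}(kG))=-\tfrac34\gamma k+O(1).$$
By $(*)$ we get $\gamma=0$. Consequently
$$\chi(K+kG)=O(1),\qquad\chi(S+kG)=\tfrac12(G\cdot S^2)\,k+O(1).$$
Using $(*)$ again, $h^1(K+kG)$ is bounded and $G\cdot S^2\le0$.

(3) Let $\Sigma$ be the singular subspace of $S$, defined by the Jacobian ideal, and let $[\Sigma]$ be its 1-cycle. There is an exact sequence
$$0\to T_{X_0}(-\log S)\to T_{X_0}\to\mathcal O_S(S)\to\mathcal O_\Sigma(S)\to0 .$$
The first sheaf is reflexive, hence locally free outside a finite set. By (2),
$$\chi\big(T_{X_0}(-\log S)(kG)\big)=\big(G\cdot[\Sigma]-\tfrac12G\cdot S^2\big)k+O(1).$$
Both summands of the coefficient are non-negative, so $(*)$ forces $G\cdot[\Sigma]=0$.

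Thus $D\cdot\Gamma=0$ for every curve $\Gamma\subset\operatorname{Sing}(D_{\rm red})$. In particular *all exceptional components of $P$ are null*. Put $L_i=(1+\mu_i)D|_{V_i}$. By (0.4) we also have $\Delta_i\cdot L_i=0$, and so
$$L_i^2=K_{V_i}\cdot L_i=0 .$$
The direct image of the canonical sheaf of a desingularisation of $D_i'$ embeds in $\omega_{D_i'}$. Hence
$$h^0(V_i,K_{V_i}+kmD)\le h^0(K+D_i'+kG)+h^1(K+kG)=O(1).\tag{$**$}$$

(4) All positive components are strict transforms $S_i$. Choose one with $\mu_i$ minimal. Then all components of $N_{\mu_i-\varepsilon}=B_{\mu_i}^\flat$ are null. By Theorem 3.1, $P$ is torsion on this divisor, hence on its restriction $(B^i)^\flat$ to $S_i$.

We claim that $V_i$ has an elliptic fibration $f$ such that a multiple of $L_i$ is linearly equivalent to a fibre plus an effective divisor.

If $V_i$ is projective, then $\kappa(L_i)=1$ by Lemma 2.5. The moving part of a suitable multiple is orthogonal to $L_i$, so by the index theorem it is numerically proportional to $L_i$. It has square zero and defines a fibration, which is elliptic because $K_{V_i}\cdot L_i=0$.

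If $V_i$ is not projective, then $L_i$ is represented by a non-zero effective $\mathbf Q$-divisor which is non-negative on all curves. This excludes $a(V_i)=0$: in that case $V_i$ is bimeromorphic to a torus or a K3 surface, and its curves have negative definite intersection matrix. So $a(V_i)=1$. The algebraic reduction is elliptic and all curves are vertical, so the claim follows from Zariski's lemma.

Since $f_*\omega_{V_i}\ne0$, the claim shows that $h^0(V_i,K_{V_i}+kmD)$ is unbounded. This contradicts $(**)$. ∎

We now supply the lemmas.

**2.3 Lemma** *In the situation (2.1), suppose that some null component $S_i$ is not projective. Then $D=d_iD_i$, the surface $D_i$ is normal with only Du Val singularities, and $D$ is torsion on $D_i$. The first non-empty $Z_\mu$ is $Z_{\mu_i}=D_i$. In particular all components of $P$ are null.*

**Proof.** Both $K_{V_i}$ and $\Delta_i$ are $\mathbf Q$-effective and their sum is torsion. So $K_{V_i}\sim_{\mathbf Q}0$ and $\Delta_i=0$. Hence $B^i\le0$, and $S_i$ is a connected component of $N_{\mu_i}$. By (0.6), $D_i$ is normal and is a connected component of $Z_{\mu_i}$.

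Since $\Delta_i=0$, the singularities of $D_i$ are Du Val and no curve of $D_i$ lies on another $D_j$. The support of a Cartier divisor in a Cohen–Macaulay space is locally connected in codimension one, so $D=d_iD_i$. By (0.6) again, $N_{\mu_i}$ is connected, hence equal to $S_i$. ∎

**2.4 Lemma** *Assume that $a(X)=0$ and that $P$ has a positive component. Let $X_0$ and $G$ be as in step (2) above. Let $\mathcal F$ be a coherent sheaf on $X_0$ which is locally free outside a finite set. Then $h^q(\mathcal F(kG))$ is bounded for $k\ge0$ and $q\ne1$.*

**Proof.** (1) After a modification over finitely many points, the pull-back of $\mathcal F$ modulo torsion is locally free. This changes the cohomology by bounded amounts. Further blow-ups with smooth centres do not change it at all. So we may assume that $\mathcal F$ is a vector bundle on a smooth model dominating $Y$, on which $G=\sum g_iG_i$ has connected simple normal crossing support. Some $G_i$ is positive. By Lemma 2.3 the null components are projective.

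All meromorphic functions are constant, so linearly independent sections of a vector bundle are independent at the general point. Thus $h^0$ is at most the rank, and by duality so is $h^3$. Put $F=\mathcal F^*\otimes K$, with $K$ the canonical bundle of our model. Then
$$h^2(\mathcal F(kG))=h^1(F(-kG))\le h^1(F)+h^0(kG,F).$$
It remains to bound the last term.

(2) We prove an estimate of Izumi type. Let $0\ne s\in H^0(kG,F)$. Let $x_ig_i$ be the vanishing order of $s$ along $G_i$, with $x_i=k$ if $s$ is generically zero there. Put $A=\sum x_ig_iG_i$ and $x=\min x_i$. Then $x<k$.

If $x_i<k$, the section $s$ induces a non-zero map $\mathcal O(A)|_{G_i}\to F|_{G_i}$. By (0.2) there is a constant $c>0$, independent of $k$ and $s$, such that
$$\deg A|_{G_i}=x_i\deg G|_{G_i}+\sum_{j\ne i}w_{ij}(x_j-x_i)\le c,\qquad w_{ij}=g_j\deg G_j|_{G_i}.\tag{+}$$
Here $w_{ij}>0$ if $G_j$ meets $G_i$, and $w_{ij}=0$ otherwise. Also $\deg G|_{G_i}\ge0$.

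If $x_i\le x+t<k$, then (+) gives $x_j\le x+c'(1+t)$ for every $G_j$ meeting $G_i$, with a uniform constant $c'$. Start from a component with $x_i=x$ and use connectedness. We obtain a constant $c''$ such that either $x\ge k-c''$, or $x_j\le x+c''<k$ for all $j$. In the second case, (+) for a positive component bounds $x$ from above.

So there is an integer $l$, independent of $k$ and $s$, with $x<l$ or $x\ge k-l$. For $k>2l$ this yields
$$h^0(kG,F)\le h^0(lG,F)+h^0\big(lG,F((l-k)G)\big).$$

(3) The sheaf $\mathcal O_{lG}$ has a finite filtration whose quotients are line bundles on the $G_i$. So it suffices to bound $h^0(G_i,F'(-kG))$ for a fixed vector bundle $F'$ on $G_i$. If $G_i$ is positive, this number vanishes for large $k$ by (0.2). If $G_i$ is null, it is bounded because the numerically trivial line bundles on a projective surface form a bounded family. ∎

The last lemma is close to Sakai's study of nef divisors on surfaces [Sa83].

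**2.5 Lemma** *Let $V$ be a smooth projective surface, $\Delta\ge0$ a $\mathbf Q$-divisor, and $L\sim_{\mathbf Q}K_V+\Delta$. Assume that $L$ is nef, $L\not\equiv0$ and $L^2=K_V\cdot L=0$. Let $h:S\to V$ be a birational morphism from a smooth surface, and write $K_S+B=h^*(K_V+\Delta)$. If $h^*L$ is torsion on $B^\flat$, then $\kappa(L)=1$.*

**Proof.** (1) Contracting $L$-trivial $(-1)$-curves preserves the hypotheses, so assume there are none.

We first show that $L$ is torsion on $\Delta^\flat$. Put $A=h^*\Delta^\flat-K_{S/V}$. Since $(1+\delta)\Delta^\flat\le\Delta$ for small $\delta>0$, we have $A^+\le B^\flat$. Moreover $h_*\mathcal O(-A)=\mathcal O(-\Delta^\flat)$ and $R^1h_*\mathcal O(-A)=0$. As in (0.6) we get $h_*\mathcal O_{A^+}=\mathcal O_{\Delta^\flat}$, so a trivialisation descends.

(2) The class $L$ is positive on every $K_V$-negative extremal ray. Indeed, if $L$ vanished on the fibre of a ruling, it would be proportional to that fibre, contradicting $K_V\cdot L=0$. By the cone theorem $K_V+tL$ is nef for large $t$. It is orthogonal to $L$, so $K_V\equiv cL$ by the index theorem, and $\Delta\equiv(1-c)L$.

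If $c\ge0$, then for small $\varepsilon$ the divisor $K_V+\varepsilon\Delta$ is klt, nef and not numerically trivial. It is semi-ample, so $\kappa(L)=1$.

(3) Let $c<0$, and suppose $\kappa(L)\le0$. Now $\Delta\equiv-bK_V$ with $b>1$. Since $-K_V$ is nef and non-trivial with $K_V^2=0$, the surface $V$ is rational or a $\mathbf P_1$-bundle over an elliptic curve. We claim that, after an étale cover,
$$\Delta=bN\ \text{ with }N\text{ integral},\qquad\chi(\mathcal O_V)+h^0(\mathcal O_N)\ge2 .$$

If $V$ is rational, Riemann–Roch gives $N\in|-K_V|$. We have $\Delta\sim_{\mathbf Q}bN$ and $\kappa(N)=\kappa(L)\le0$, so $\Delta=bN$. This proves the claim.

In the elliptic ruled case the components of $\Delta$ are orthogonal, hence proportional, to $K_V$. They are therefore disjoint elliptic curves, and after an étale base change they are sections. If all their coefficients were $\le1$, then $L$ would be semi-ample by (0.8). So some component $C$ has coefficient $b_1>1$. By (1), $L|_C\sim_{\mathbf Q}(b_1-1)C|_C$ is torsion. After another étale base change $\mathcal O_C(C)$ is trivial.

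If $\Delta$ had a second component, $V$ would be a product and $K_V+\Delta$ would come from $\mathbf P_1$, giving $\kappa(L)=1$. So the claim holds with $N=2C$, for which $h^0(\mathcal O_N)=2$.

(4) Since $b>1$ we have $N\le\Delta^\flat$. Choose $k>0$ such that $kL$ is a line bundle which is trivial on $N$. As $H^2(K_V+kL)=0$, the map $H^1(K_V+N+kL)\to H^1(\omega_N)$ is onto. Also $H^2(K_V+N+kL)=0$. Riemann–Roch gives
$$h^0(K_V+N+kL)\ge\chi(\mathcal O_V)+h^0(\mathcal O_N)\ge2 .$$
Since $N\le\Delta$, we obtain $\kappa(L)\ge1$, a contradiction. ∎

## 3. Infinitesimal neighbourhoods of the canonical divisor

**3.1 Theorem** *In the situation (2.1), suppose that all components of $N_\mu$ are null. Then $D$ is torsion on $Z_\mu$.*

**Proof.** We argue by induction over the jumps $\mu$, and work near one connected component $Z$ of $Z_\mu$. Over a neighbourhood of $Z$ write
$$N=N_\mu,\qquad N'=N_{\mu-\varepsilon},\qquad Z'=Z_{\mu-\varepsilon},\qquad W=N-N'.$$
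Thus $W$ is the reduced sum of the components whose coefficient in $B_\mu$ is a positive integer. By induction $D$ is torsion on $Z'$.

Either we are in the case of Lemma 2.3, or all components of $N$ are projective. In the second case $Z$ is Moishezon and $D|_Z\equiv0$.

(1) Suppose $Z'=\emptyset$. By Lemma 2.3 we may assume that $Z$ is Moishezon. Near $Z$ the pair $(X,\mu D)$ is log canonical, so $R=0$ in (0.7).

Let $T$ be the part of $\lfloor\Theta\rfloor$ over $Z$. With its different, $T$ is a semi log canonical surface whose log canonical divisor is $\mathbf Q$-linearly equivalent to $(1+\mu)g^*D|_T\equiv0$. Its components are normal Moishezon surfaces with rational singularities, hence projective. So $T$ is a complete algebraic variety, and $g^*D$ is torsion on $T$ by (0.8). Relative vanishing gives $g_*\mathcal O_T=\mathcal O_Z$. Hence $D$ is torsion on $Z$.

(2) Now let $Z'\ne\emptyset$. We construct a line bundle $M$ on a neighbourhood $U$ of $Z$ such that
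$$M\sim_{\mathbf Q}(1+\mu)D,\qquad M|_{Z'}\simeq\mathcal O_{Z'} .$$

First, some $\mathcal O_Z(mD)$ lies in a divisible subgroup of the kernel of $\operatorname{Pic}(Z)\to\operatorname{Pic}(Z')$. In the case of Lemma 2.3 the ideal of $Z'$ in $Z$ is nilpotent, so the whole kernel is a quotient of a vector space. Otherwise $Z$ and $Z'$ are proper algebraic spaces, and $\operatorname{Pic}^0(Z)\to\operatorname{Pic}^0(Z')$ is a homomorphism of algebraic groups [Ar]. Since $D|_Z\equiv0$ and $D|_{Z'}$ is torsion, a multiple of $D$ lies in the identity component of its kernel. That group is divisible.

So for a suitable $k$, the bundle $\mathcal O_Z(k(1+\mu)D)$ has a $k$-th root which is trivial on $Z'$. Choose $U$ with $Z$ as a deformation retract. Then $H^q(U,\mathbf Z/k)=H^q(Z,\mathbf Z/k)$ for all $q$. By the Kummer sequence our root extends to a $k$-th root $M$ of $\mathcal O_U(k(1+\mu)D)$.

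(3) On $\pi^{-1}(U)$ put $\Lambda=\pi^*M-K_Y-\lfloor B_\mu\rfloor$. Then
$$\Lambda\sim_{\mathbf Q}\{B_\mu\},\qquad\pi^*M+E_\mu=K_Y+N+\Lambda .$$
Hence there is an exact sequence
$$0\to\omega_W\otimes\Lambda\to\omega_N\otimes\Lambda\to\mathcal O_{N'}(\pi^*M+E_\mu)\to0 .$$
By Lemma 3.2 below and Serre duality on the compact Gorenstein surfaces $W$ and $N$, the map $H^1(\omega_W\otimes\Lambda)\to H^1(\omega_N\otimes\Lambda)$ is injective. Therefore
$$H^0(N,\pi^*M+E_\mu)\to H^0(N',\pi^*M+E_\mu)$$
is onto.

By (0.6) the left side is $H^0(Z,M)$. The right side contains $H^0(Z',M)$, because $E_\mu$ and $N'$ have no common component. So a trivialising section of $M|_{Z'}$ extends to some $\sigma\in H^0(Z,M)$.

On each reduced irreducible component of $Z$, either $M$ is torsion, or the component is Moishezon and $M$ is numerically trivial. Thus $\sigma$ vanishes there identically or nowhere. Since $Z$ is connected and $Z'\ne\emptyset$, it vanishes nowhere. So $M|_Z$ is trivial and $D$ is torsion on $Z$. ∎

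**3.2 Lemma** *In step (3) above, the restriction $H^1(N,\Lambda^{-1})\to H^1(W,\Lambda^{-1})$ is onto.*

**Proof.** (1) Choose $n$ with $\Lambda^n\simeq\mathcal O(n\{B_\mu\})$. Let $\tau:\hat U\to\pi^{-1}(U)$ be the associated normalised cyclic cover [EV92, §3]. Then $\Lambda^{-1}$ is an eigensheaf of $\tau_*\mathcal O_{\hat U}$. Let $\mathbb V\subset\Lambda^{-1}$ be the corresponding eigensheaf of $\tau_*\mathbf C$.

The monodromy of $\mathbb V$ around each component of $\{B_\mu\}$ is non-trivial, so its stalks vanish there. Every component of $N$ lies in $W$ or in $\operatorname{Supp}\{B_\mu\}$. Hence $H^1(N,\mathbb V)=H^1(W,\mathbb V)$, and the map
$$H^1(W,\mathbb V)\to H^1(W,\Lambda^{-1})$$
factors through $H^1(N,\Lambda^{-1})$. Put $\hat W=\tau^{-1}(W)$. It suffices to show that
$$H^1(\hat W,\mathbf C)\to H^1(\hat W,\mathcal O)\quad\text{is onto.}\tag{++}$$

(2) The divisors $W$ and $\{B_\mu\}$ have no common component. So $\hat W$ is reduced, and locally it is the quotient of a normal crossing divisor by a finite group. If all components of $W$ are projective, $\hat W$ is a complete algebraic variety with Du Bois singularities. Then (++) holds by [DB81].

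(3) Otherwise we are in the case of Lemma 2.3, and $W=S_i+W_1$ with $W_1$ lying over finitely many points. By the argument of (2), the analogue of (++) holds for $\hat W_1=\tau^{-1}(W_1)$. It also holds for $\hat S=\tau^{-1}(S_i)$. Indeed $\hat S$ has quotient singularities, and the Frölicher spectral sequence of every smooth compact surface degenerates.

The Stein factorisation of $\hat S\to D_i$ is étale over $D_i$ in codimension one, so it has quotient singularities too. It contracts the reduced curve $C=\hat S\cap\hat W_1$. Hence
$$H^1(C,\mathbf C)=H^1(C,\mathcal O)=0,\qquad H^0(C,\mathbf C)=H^0(C,\mathcal O).$$
The Mayer–Vietoris sequences for $\hat W=\hat S\cup\hat W_1$ now give (++). ∎

## 4. Existence of rational curves

In [Pe01] a negative curve is made rational by using the compactness of components of the cycle space. This compactness fails in general. We use instead the idea of the cone theorem for non-lc pairs [Am03], [Fu11].

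**4.1 Theorem** *Let $X$ be a terminal threefold with $\kappa(X)\ge0$. If $K_X$ is negative on some curve, then it is negative on some rational curve.*

**Proof.** (1) Take $0\le D\sim_{\mathbf Q}K_X$. All $K_X$-negative curves lie in $\operatorname{Supp}D$, which is the support of $Z_\mu$ for large $\mu$. Let $\mu$ be minimal such that $Z_\mu$ contains a negative curve $C$, and consider the model (0.7).

Since $C\not\subset Z_{\mu-\varepsilon}$, there is a component $T$ of $\lfloor\Theta\rfloor$ with $C\subset g(T)$, and $T\not\subset\operatorname{Supp}R$. Let $V$ be the minimal desingularisation of the normal surface $T$. Adjunction gives
$$L:=(1+\mu)D|_V\sim_{\mathbf Q}K_V+\Delta,\qquad\Delta\ge0 .$$
Curves with coefficient $>1$ in $\Delta$ lie over $Z_{\mu-\varepsilon}$, so $L$ is non-negative on them. On the other hand $L$ is negative on a curve dominating $C$. It suffices to find an $L$-negative rational curve on $V$.

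(2) Suppose that $C'$ is a curve with $L\cdot C'<0$ and $C'^2\le0$. Its coefficient in $\Delta$ is at most 1, so
$$(K_V+C')\cdot C'\le L\cdot C'<0 .$$
Thus $C'$ is rational. This settles the case that $V$ is not projective, since then all curves have square $\le0$.

If $V$ is projective, take an extremal ray of $\overline{NE}(V)$ on which $L$ is negative. If $K_V$ is negative on it, it is spanned by a rational curve. Otherwise some component $C'$ of $\Delta$ is negative on it. Then $C'$ spans the ray and $C'^2<0$, so the previous argument applies. ∎

**4.2 Proof of Theorems 1 and 2.** By (0.3) we may assume that $X$ is terminal. Theorem 1 follows from (1.1) if $a(X)>0$ and from (2.2) if $a(X)=0$.

In Theorem 2, each of (a) and (b) clearly prevents semi-ampleness. Assume that neither holds. By (4.1), $K_X\cdot C\ge0$ for all curves $C$. Choose $m$ such that the base locus of $|mK_X|$ is the stable base locus, and let $mD$ be a general member.

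On a resolution $Y$ of the linear system, the moving part $M$ of this member is smooth, and $K_M=(K_Y+M)|_M$ is $\mathbf Q$-effective on each component. So no component of $D$ is of class VII, and $D$ is weakly nef by (0.5). If $a(X)>0$, apply (1.1). If $a(X)=0$, then $D=0$ by (2.2), so $K_X$ is torsion. ∎

**4.3 Examples.** (1) *Alternative (b) cannot be omitted.* Let $\tilde A$ be the blow-up of an abelian surface in a point, with exceptional curve $\ell$. Let $X$ be the complement of the zero section in $\mathcal O(\ell)$, divided by multiplication by 2. This is a principal elliptic bundle over $\tilde A$.

The preimage $H$ of $\ell$ is the Hopf surface $(\mathbf C^2\setminus0)/\langle2\rangle$, and $K_X=\mathcal O(H)$. So $\kappa(X)=0$ and $K_X$ is not semi-ample. A rational curve in $X$ would lie in $H$, which contains none.

(2) *The assumption $\kappa\ge0$ cannot be omitted* (cp. [Ma17]). By [Mc02] there is a K3 surface $S$ without curves and with an automorphism $\varphi$ multiplying the 2-form by a number of modulus one which is not a root of unity. Let $X$ be the quotient of $S\times\mathbf C^*$ by $(s,z)\mapsto(\varphi(s),2z)$. Then $K_X$ is hermitian flat, hence nef, and $\kappa(X)=-\infty$. There is no rational curve in $X$, and the only surfaces are the K3 fibres.

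(3) *Contractions need not exist.* Apply Hironaka's construction to two smooth curves in an abelian threefold which meet in exactly two points, with distinct tangents. That is, blow up the two curves in opposite orders at the two points. The result $X$ is a Moishezon manifold with $K_X=E_1+E_2$, the sum of two ruled surfaces.

The $K_X$-negative rational curves are the irreducible fibres of the $E_i$. Each $E_i$ also has a reducible fibre with a $K_X$-trivial component. A non-trivial contraction with $-K_X$ relatively ample would contract a $K_X$-negative rational curve. By rigidity it would contract all fibres of some $E_i$, including the $K_X$-trivial curve. This is impossible.
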